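\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{On the quantization of Calabi-Yau and Landau-Ginzburg B-models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complete K\"ahler manifold of dimension at least two with a holomorphic volume form. We prove that the BCOV theory of $X$, as formulated by Costello and Li, can be quantized in all genera, and that the dilaton equation determines the quantization up to homotopy. This defines higher genus B-model invariants of every compact Calabi-Yau manifold, and an effective quantization of every Landau-Ginzburg model $(X,f)$. The obstruction groups are computed by turning on a superpotential. They localize to its critical points, and the splitting off of squares reduces them to dimension three, where they vanish by invariant theory.
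\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In genus zero the B-model is a part of Hodge theory. For an isolated singularity it is K.~Saito's theory of primitive forms \cite{Sa}, and for a compact Calabi-Yau manifold it is the construction of Barannikov and Kontsevich \cite{BK}. Li and Wen \cite{LW} placed both in one framework, based on the dGBV algebra $(\PV(X),\dbar_f,\pa)$ of polyvector fields.

Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} proposed that the higher genus B-model is obtained by quantizing a field theory of polyvector fields. Costello and Li \cite{CL1} made this precise in every dimension. A quantization is a family of effective actions $F=\sum\hbar^gF_g$ which is local at small scales and solves the renormalization group equation and the quantum master equation. Bringing Landau-Ginzburg models into this theory is one of the stated aims of \cite{LW}. The theory is not renormalizable by power counting, and two questions arise at each genus:
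\begin{itemize}
\item[(1)] \textbf{Anomalies.} Can the quantum master equation be solved?
\item[(2)] \textbf{Ambiguities.} Do local counterterms change the solution?
\end{itemize}

We answer both. Throughout, $X$ is a connected complex manifold of dimension $n\ge2$, with a nowhere vanishing holomorphic $n$-form $\Omega$ and a complete K\"ahler metric.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(1)] The BCOV theory of $(X,\Omega)$ has a quantization satisfying the dilaton equation (Definition \ref{def-quant}). Any two such quantizations are homotopic.
\item[(2)] If $X$ is compact, the resulting correlation functions
$$F_{g,N}:\operatorname{Sym}^N\big(H^\bullet(X,\wedge^\bullet T_X)[[u]]\big)\to\C,\qquad N\ge1,$$
do not depend on the choice of quantization.
\item[(3)] For every holomorphic function $f$ on $X$, there is a solution of the renormalization group equation and of the quantum master equation whose classical limit is the Landau-Ginzburg theory $(\PV_c(X)[u],\dbar_f+u\pa,\{-,-\})$.
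\end{enumerate}
\end{theorem}

The theorem applies to the following classes.
\begin{enumerate}
\item[(a)] Compact Calabi-Yau threefolds, the case of \cite{BCOV}. For $g\ge2$ the dilaton equation defines the free energy $F_{g,0}=F_{g,1}(u)/(2g-2)$. Thus locality and the dilaton equation leave no ambiguity in it.
\item[(b)] Compact Calabi-Yau manifolds of any other dimension $n\ge2$.
\item[(c)] The Landau-Ginzburg models of \cite{LW}: polynomials on $\C^n$, Laurent polynomials on $(\C^*)^n$, and crepant resolutions of orbifold models. No condition on $f$ at infinity is needed.
\end{enumerate}

The analogue of (1) for elliptic curves is due to Costello and Li \cite{CL1,Li}. For $n$ odd, they quantized the theory on flat $\C^n$ by coupling it to holomorphic Chern-Simons theory \cite{CL2}. Williams \cite{Wi} analysed holomorphic theories on flat space at one loop. Wang and Yan \cite{WY} proved the convergence of Feynman integrals on compact real analytic K\"ahler manifolds and used it to define B-model invariants of threefolds. There is also a categorical approach to the higher genus B-model; see \cite{AT}. As far as we know, the existence and uniqueness problem of \cite{CL1} was open for compact Calabi-Yau manifolds of dimension greater than one.

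We do not use an open string sector. We show instead that the obstruction groups vanish for $g\ge2$. They are Gelfand-Fuks cohomology groups of formal polyvector fields. For $n=3$, the Hodge weight forces an anomaly to be quartic in the fields, and it is then excluded by an elementary argument. For other $n$, we regard the degree zero component $h$ of the field as a superpotential. The cohomology is supported where $dh=0$, and in the relevant degrees it only sees singularities of types $A_1$ and $A_2$. These are stably independent of $n$. So Landau-Ginzburg models enter the proof even when $X$ is compact. In genus one the obstruction group need not vanish, and we compute the anomaly itself.

The localization is a higher dimensional relative of the quasi-triviality theorem of Liu and Zhang \cite{LZ}. The reduction to $A_2$ points is modelled on Milanov's proof of the analyticity of the ancestor potential \cite{Mi}. The horizontal complex is standard in local BRST cohomology \cite{BBH}.

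We do not treat the string equation or the comparison with Gromov-Witten or categorical invariants. In (3) we construct the effective actions at finite scale, but not their infrared limit.

\medskip
\noindent\textbf{Conventions}
\begin{itemize}
\item Symmetry and commutators are graded. The number of arguments of a multilinear form is its \emph{arity}.
\item Functionals are formal power series in the fields, taken modulo constants.
\item $\iota_\eta$ is the derivative of a functional in the direction of a fixed field $\eta$.
\end{itemize}

\section{Quantum BCOV theory}

\subsection{The classical theory}

Let $\PV^{i,j}(X)=\mathcal A^{0,j}(X,\wedge^iT_X)$. As in \cite{LW}, contraction with $\Omega$ identifies $\PV(X)$ with differential forms, and we transport $\dbar,\pa,\dbar^*,\Lambda$ and the Laplacian $\Box=[\dbar,\dbar^*]$ along this identification. Put
$$\Tr\alpha=\int_X(\alpha\vdash\Omega)\wedge\Omega,\qquad\{\alpha,\beta\}=\pa(\alpha\beta)-(\pa\alpha)\beta-(-1)^{|\alpha|}\alpha\,\pa\beta .$$
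The fields are $q=\sum_kq_ku^k\in\PV(X)[[u]]$, with differential $Q=\dbar+u\pa$.

The Taylor coefficients of a functional are symmetric distributions on $X^N$, $N\ge1$, whose supports are proper over each factor. A functional is \emph{local} if each coefficient is the integral of a polydifferential expression. We give a coefficient with arguments in $u^{k_a}\PV^{i_a,j_a}$ the
$$\text{degree}\ \ \sum_a(i_a-j_a),\qquad\text{Hodge weight}\ \ \nu=\sum_a(1-k_a-i_a).$$
These are linear combinations of the two gradings of \cite{CL1}. For fixed $\nu$ and $N$, only finitely many powers of $u$ occur.

The classical action is
$$I(q)=\sum_{N\ge3}\frac{\langle q,\dots,q\rangle}{N!},\qquad\langle u^{k_1}\alpha_1,\dots,u^{k_N}\alpha_N\rangle=\binom{N-3}{k_1,\dots,k_N}\Tr(\alpha_1\cdots\alpha_N).$$
Let $K_0$ be the kernel of $\pa$ with respect to $\Tr$, placed in the $u^0$ components. It defines a bracket $\{-,-\}_0$ on local functionals. With the appropriate sign of $K_0$, the classical master equation holds \cite{CL1}, and $\delta=Q+\{I,-\}_0$ is induced by the vector field
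\begin{equation}\label{dq}
\delta q=Qq-\pa\,p(q),\qquad p(q)=\tfrac12q_0^2+(\text{terms involving some }q_k,\ k\ge1).
\end{equation}
Here $p(q)$ is the gradient of $I$ with respect to $q_0$.

There is a second set of coordinates $\mu$ on the space of fields, defined by
\begin{equation}\label{cone}
q=\big[u-ue^{-\mu/u}\big]_+ ,
\end{equation}
where $[\ ]_+$ keeps the non-negative powers of $u$. This change of coordinates contains no derivatives and preserves both gradings. The coefficient of $u^{-1}$ in $u-ue^{-\mu/u}$ is $-p(q)$. This is Givental's description of the genus zero theory of a point; see \cite{CL1}. Applying $Q$ to $u-ue^{-\mu/u}$ gives
\begin{equation}\label{dmu}
\delta\mu=Q\mu-\tfrac12\{\mu,\mu\}.
\end{equation}

The \emph{dilaton operator} is $\cD=\iota_u-\mathrm{Eu}$, where $u$ is the constant field $u\cdot1$ and $\mathrm{Eu}$ multiplies a coefficient by its arity. It is the vector field $q\mapsto u-q$. By \eqref{cone}, in the coordinates $\mu$ it is translation by $u$. We have $[\cD,\delta]=0$ and $\cD I=-2I$.

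\subsection{Effective quantization}

The K\"ahler identities give $\dbar^*\pa e^{-s\Box}=\sqrt{-1}\,\pa\Lambda e^{-s\Box}\pa$. So the kernel of this operator has the form $(\pa\otimes\pa)A_s$, with $A_s$ smooth for $s>0$.

A \emph{regulator} is a pair $r=(L,\rho)$, where $L>0$ and $\rho$ is a symmetric, properly supported function on $X\times X$ equal to $1$ near the diagonal. Its propagator is
$$P_r=(\pa\otimes\pa)\Big(\rho\int_0^LA_s\,ds\Big).$$
It is killed by $\pa$ in each variable. The differences $P_r-P_{r'}$ are smooth, and $K_0$ differs from $QP_r$ by a smooth kernel $K_r$. Let $\pa_P$ denote contraction with a kernel $P$, let $\Delta_r=\pa_{K_r}$, and let $\{-,-\}_r$ be the associated bracket. Signs are fixed by
$$[Q,\pa_{P_r-P_{r'}}]=\Delta_{r'}-\Delta_r .$$
For compact $X$ we may take $\rho=1$. For a Ricci-flat metric this gives the kernels of \cite{CL1}.

\begin{definition}\label{def-quant}
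An \emph{effective family} consists of functionals $F[r]=\sum_{g\ge0}\hbar^gF_g[r]$ such that
\begin{enumerate}
\item[1)] $e^{F[r]/\hbar}=e^{\hbar\pa_{P_r-P_{r'}}}e^{F[r']/\hbar}$;
\item[2)] each Taylor coefficient has an asymptotic expansion in local functionals as $L\to0$, and $F_0[r]\to I$;
\item[3)] $F_g$ has degree $0$ and Hodge weight $(n-3)(g-1)$.
\end{enumerate}
It is a \emph{quantization} if it solves the quantum master equation
$$QF[r]+\hbar\Delta_rF[r]+\tfrac12\{F[r],F[r]\}_r=0.$$
It satisfies the \emph{dilaton equation} if $\cD F_g[r]=(2g-2)F_g[r]$ for all $g$. A \emph{homotopy} is a family with all these properties and with coefficients in the polynomial de Rham algebra of an interval.
\end{definition}

\subsection{Obstruction theory}

Let $\Loc_g$ be the complex of local functionals of Hodge weight $(n-3)(g-1)$, with differential $\delta$. The analytic input of this paper is the following theorem of Costello \cite[Chapters 2 and 5]{Co}, where non-compact manifolds are also treated. Its proof needs only that the propagator is a differential operator applied to a heat kernel, and it is used in this form in \cite{CL1}.

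\begin{theorem}[\cite{Co,CL1}]\label{costello}
Let $F$ be an effective family modulo $\hbar^g$, where $g\ge1$.
\begin{enumerate}
\item[1)] $F$ extends modulo $\hbar^{g+1}$. A family which solves the renormalization group equation linearized at $F_0$, and has a local asymptotic expansion, is the tree level flow of a unique local functional. In particular the extensions form a torsor under $\Loc_g^0$.
\item[2)] If $F$ solves the quantum master equation modulo $\hbar^g$, then the $\hbar^g$ term of that equation for an extension is the flow of a cocycle $O_g\in\Loc_g^1$. Changing the extension by $S\in\Loc_g^0$ adds $\delta S$ to $O_g$.
\item[3)] The class of $O_1$ over an open set depends only on the restrictions of $\Omega$ and of the metric to that set.
\end{enumerate}
Statements 1) and 2) also hold with coefficients in the de Rham algebra of an interval.
\end{theorem}

Put $\Def_g=\ker\big(\cD-(2g-2):\Loc_g\to\Loc_g\big)$.

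\begin{lemma}\label{dilaton}
The operator $\cD-(2g-2)$ is surjective on $\Loc_g$. For families satisfying the dilaton equation, statements 1) and 2) of Theorem \ref{costello} hold with $\Def_g$ in place of $\Loc_g$.
\end{lemma}
\begin{proof}
On Lagrangian densities, $\iota_u$ is the partial derivative with respect to the undifferentiated $u\PV^{0,0}$ component of the field. So $\iota_u$ is surjective from arity $N+1$ to arity $N$. The equation $(\cD-2g+2)S=G$ can therefore be solved by induction on arity.

The operator $\cD-2\hbar\pa_\hbar$ commutes with $Q$, $\hbar\Delta_r$ and $\hbar\pa_{P_r-P_{r'}}$, since the kernels have only $u^0$ components. Suppose that the dilaton equation holds below genus $g$, and choose any extension. Then $(\cD-2g+2)F_g[r]$ solves the linearized renormalization group equation, so it is the flow of a local functional. By surjectivity we can change the extension to make it vanish. The extensions with this property form a torsor under $\Def_g^0$. The same commutation relations show that their obstructions lie in $\Def_g^1$.
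\end{proof}

\section{Local cohomology}

\subsection{Reduction to the formal disc}

Let $V=\C[[x_1,\dots,x_n]][\theta_1,\dots,\theta_n][[u]]$ be the space of formal holomorphic fields, where $\theta_i$ stands for $\pa/\pa x_i$ and $\Omega=dx_1\cdots dx_n$. Let $C(V)$ be the product, over $N\ge1$, of the spaces of continuous symmetric $N$-linear forms on $V$, with differential $\delta$.

The degree $m$ of a cochain is the sum of the polyvector degrees of its arguments. If it takes $d$ derivatives in total, its \emph{scaling weight} is
$$w=(d-m)/n .$$
The differential preserves $\nu$ and $w$. For fixed $(\nu,w)$, each arity is finite dimensional. The next theorem is proved in Section \ref{sec-vanishing}.

\begin{theorem}\label{key}
Let $g\ge1$, $\nu=(n-3)(g-1)$ and $w=2g-2$. Then $H^m(C(V))_{\nu,w}=0$ for $m\le2n$. For $m=2n+1$ this group is zero if $g\ge2$, and finite dimensional if $g=1$.
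\end{theorem}

\begin{proposition}\label{global}
Theorem \ref{key} implies the following. We have $H^i(\Def_g)=0$ for $i\le0$, and also for $i=1$ if $g\ge2$. A class in $H^1(\Def_1)$ is zero if it becomes exact in $\Loc_1$ over some non-empty open set.
\end{proposition}
\begin{proof}
By \cite[Chapter 5]{Co}, $\Loc_g$ is quasi-isomorphic to the de Rham complex of $X$, shifted by $2n$, with coefficients in the flat bundle of cochains on jets of fields. By Lemma \ref{dilaton}, $\Def_g$ is then computed by the de Rham complex with coefficients in
$$K=\operatorname{Cone}(\cD-w)[-1],\qquad w=2g-2 .$$
Filter by the form degree. The first differential acts fibrewise. By a partition of unity, its cohomology can be computed in charts where $\Omega=dx_1\cdots dx_n$, with coefficients in a vector space of compactly supported forms. Filtering by arity and using the formal Dolbeault lemma, we may replace jets of fields by $V$.

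Let $E=\sum x_i\theta_i$, so that $\pa E=n$. In the coordinates $\mu$, equation \eqref{dmu} shows that $[\delta,\iota_E]$ is, up to sign, the vector field $\mu\mapsto nu-\{E,\mu\}$. The first term is $n\cD$. The vector field $\{E,\mu\}$ multiplies a cochain of scaling weight $w'$ by $nw'$. Hence $\cD$ is homotopic to the scaling weight operator.

It follows that $\cD-w$ is null-homotopic on the part of scaling weight $w$, and a quasi-isomorphism on its complement. The former part is a product of finite dimensional spaces, so its cohomology vanishes with coefficients in any vector space whenever it vanishes over $\C$. The fibrewise cohomology of $K$ in degree $m$ is therefore
$$H^m(C(V))_{\nu,w}\oplus H^{m-1}(C(V))_{\nu,w}.$$
A class in $H^i(\Def_g)$ involves only fibre degrees $m\le2n+i$. This proves the vanishing statements.

For $g=1$, taking the $0$-form component embeds $H^1(\Def_1)$ in the parallel sections of a finite rank bundle with fibre $H^{2n+1}(C(V))_{0,0}$. This map factors through $H^1(\Loc_1)$ and commutes with restriction to open sets. A parallel section which vanishes on an open set is zero.
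\end{proof}

\subsection{The horizontal complex}

Let $D_1,\dots,D_n$ be the total derivatives. For a $\C[D]$-module $M$, let $H^r_{\rm hor}(M)$ be the cohomology of $(M\otimes\wedge[dx],\sum dx_iD_i)$. Call $M$ \emph{regular} if $H^r_{\rm hor}(M)=0$ for $r<n$. Free modules are regular. The tensor product of a free module with any module is free.

For a complex of cochains $C$, put
$$T=\Big(C\otimes\wedge[dx],\ \delta+\sum dx_iD_i\Big),\qquad\cL=H^n_{\rm hor}(C).$$
Each $dx_i$ has degree $1$, Hodge weight $0$ and scaling weight $-1/n$. Thus $\cL$ consists of constant coefficient Lagrangians modulo total derivatives. We grade it by the degree in $C$, and count $dx_1\cdots dx_n$ in its scaling weight. If $C$ is regular, then
\begin{equation}\label{TL}
H^m(T)=H^{m-n}(\cL).
\end{equation}
Since $D_i=\pm[\delta,\iota_{\theta_i}]$, conjugation by $\exp(\pm\sum dx_i\iota_{\theta_i})$ gives
\begin{equation}\label{TC}
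H(T)=H(C)\otimes\wedge[dx].
\end{equation}
In the same way, linear divergence-free vector fields act trivially on $H(C)$. So $H(C)$ is a summand of the $\mathfrak{sl}_n$-invariant part of $H(T)$. \emph{From now on, $H(T)_{\nu,w}$ and $H(\cL)_{\nu,w}$ denote the invariant parts.}

Let $\g^i$ be the space of $\pa$-closed formal polyvector fields of degree $i$, and let $\g=\bigoplus_{i=0}^{n-1}\g^i$. This is a Lie superalgebra. Its cochains have the differential $\delta q=-\frac12\{q,q\}$. We write the universal element as $q=h+\xi+\pi_2+\dots+\pi_{n-1}$, where $h$ is a function and $\xi$ is a divergence-free vector field.

\begin{lemma}\label{tensor}
For any $\C[D]$-module $M$, and for $1\le i\le n-1$ and $a>0$,
$$H^{n-a}_{\rm hor}\big(M\otimes(\g^i)^\vee\big)=H^{i-a}_{\rm hor}(M).$$
In particular $M\otimes(\g^i)^\vee$ is regular if $M$ is.
\end{lemma}
\begin{proof}
The dual of the exact sequence $0\to\g^i\to\PV^i\to\dots\to\PV^0\to0$ of formal polyvector fields is a free resolution of $(\g^i)^\vee$. Tensor it with $M$ and divide by the $D_j$. The result is the horizontal complex of $M$ in degrees $0,\dots,i$.
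\end{proof}

\begin{lemma}\label{minimal}
Suppose that $H^m(T(\g))$ has no part of positive scaling weight for $m<2n$. Then for $w\ge0$ and $m\le2n+1$, restriction to $\g$ is an injection
$$H^m(T(V))_{\nu,w}\hookrightarrow H^m(T(\g))_{\nu,w}.$$
\end{lemma}
\begin{proof}
Let $\Theta=\theta_1\cdots\theta_n$. The cohomology of $(V,u\pa)$ is $V'=\g\oplus\C[[u]]\Theta$. By \eqref{dq}, the vector field $\delta$ is tangent to $V'$ in the coordinates $q$. Filtering by arity shows that $T(V)\to T(V')$ is a quasi-isomorphism.

Let $c_k$ be the coordinate on $V'$ dual to $u^k\Theta$. It has degree $n$ and scaling weight $-1$, and $\delta c_k=0$. Filter by the number $\ell$ of factors $c_k$. This filtration is finite in each degree. By \eqref{dq}, its graded pieces are products of complexes $c_{k_1}\cdots c_{k_\ell}\cdot T(\g)$. For $\ell\ge1$ the second factor has scaling weight $w+\ell>0$ and degree $m-n\ell\le n+1<2n$. So only $\ell=0$ contributes.
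\end{proof}

The hypothesis of this lemma is proved in Proposition \ref{localization}.

\subsection{Hodge weight zero}

Hodge weight zero occurs in genus one for all $n$, and in all genera for $n=3$.

\begin{proposition}\label{weightzero}
Let $w\ge0$ be an integer. Then $H^m(T(\g))_{0,w}=0$ for $m\le2n$. The group $H^{2n+1}(T(\g))_{0,w}$ is the space of invariant cocycles in $\cL^{n+1}(\g)_{0,w}$. It is finite dimensional, and it is zero if $n=3$ and $w\ge2$.
\end{proposition}
\begin{proof}
A cochain with $\nu=0$ either has a function among its arguments, or has only vector fields as arguments. In the first case it lies in a free $\C[D]$-module. For the second case, note that $(\g^1)^\vee$ is torsion-free, so its positive tensor powers have no $H^0_{\rm hor}$. By Lemma \ref{tensor}, its tensor powers of order at least two are regular. For the first power, the only class below the top horizontal degree is the $(n-1)$-form $\xi\vdash\Omega$, which has $w=-1$. So \eqref{TL} applies in scaling weight $w\ge0$.

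Since $\nu=0$, an element of $\cL^j$ has arity exactly $j$. Its symbol is a polynomial in momenta $p_1,\dots,p_j$ with $\sum p_a=0$, and is multilinear in the polyvector values of the arguments. Suppose that it is $SL_n$-invariant of scaling weight $w$. It has $n(w+1)$ more momenta than vector indices. By the first fundamental theorem of invariant theory, each of its terms contains $w+1$ determinants of $n$ momenta. For $j\le n$ these determinants vanish. For $j=n+1$ they are all $0$ or $\pm\det(p_1,\dots,p_n)$. This proves everything except the last assertion.

Let $n=3$ and $w\ge2$, and let $\varphi\in\cL^4$ be an invariant cocycle. Its symbol is divisible by $\det(p_1,p_2,p_3)^3$. So $\iota_\eta\varphi=0$ whenever the coefficients of $\eta\in\g$ are polynomials of degree at most two.

Let $\mathfrak a$ be the space of polynomial $\eta\in\g$ with $\iota_\eta\varphi=0$. For a vector field $\eta\in\mathfrak a$, Cartan's formula gives $L_\eta\varphi=0$. Hence $\{\eta,\mathfrak a\}\subset\mathfrak a$. Polynomial divergence-free vector fields are generated by those of degree at most two. Indeed, each homogeneous piece is an irreducible $\mathfrak{sl}_3$-module, and $[x_1^2\pa_2,x_2^k\pa_3]\ne0$ for $k\ge1$. So $\mathfrak a$ contains all these vector fields. It also contains $x_1$, and therefore all polynomial functions.

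Each component of $\varphi$ has either a vector field as an argument, or two functions. Single out that vector field, or one of the functions. The other three arguments span a free $\C[D]$-module, since a regular graded module which is bounded below is free. After integration by parts, the component is thus a differential operator applied to the chosen argument. It kills all polynomials, so it is zero.
\end{proof}

\section{Landau-Ginzburg backgrounds}

\subsection{Localization to the critical locus}

Let $R=\C[h_\alpha]$ be the ring of jets of $h$ at the origin, and let $J=\Spec R$. In this section cochains include constants, which makes no difference in positive scaling weight. Then $C(\g)=R\otimes G$, where $G$ is generated by the jets of $\xi$ and of the $\pi_i$.

The differential acts on $R$ by vector fields with coefficients in $G$. So $C(M)=M\otimes G$, $T(M)$ and $\cL(M)$ are defined for localizations and local cohomology modules $M$ of $R$. Formula \eqref{TC} holds for them.

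Write $h_i=\pa h/\pa x_i$, and let $Z=\{h_1=\dots=h_n=0\}\subset J$. Put
$$B=H^n_Z(R)=R\big[(h_1\cdots h_n)^{-1}\big]\Big/\sum_iR\big[(h_1\cdots\widehat{h_i}\cdots h_n)^{-1}\big].$$
Elements of $\cL(B)$ are Grothendieck residues at the critical points of $h$.

\begin{lemma}\label{nocrit}
Let $A$ be obtained from $R$ by inverting a non-empty set of the $h_i$. Then $H(T(A))$ has no part of positive scaling weight.
\end{lemma}
\begin{proof}
Assume that $h_1$ is inverted, and put $h_0=h(0)$. Define formal coordinates with coefficients in $A$ as follows. Set $y_1=h-h_0$ and $y_j=x_j$ for $j\ge3$. Let $y_2$ be the unique solution of $dy_1\cdots dy_n=\Omega$ which vanishes on $x_2=0$.

Apply to $q$ the gauge transformation given by this change of coordinates. That is, express $q$ in the coordinates $y$, and correct $\xi$ by the Maurer-Cartan form of the family of coordinate changes. The result $\tilde q=h_0+y_1+\tilde\xi+\sum\tilde\pi_i$ again satisfies $\delta\tilde q=-\frac12\{\tilde q,\tilde q\}$. In particular $\tilde\xi(y_1)=\pm\delta h_0$ is constant in $y$.

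Giving $\xi$ is equivalent to giving $\tilde\xi$ together with the $\delta h_\alpha$ for $\alpha\ne0$. Write $\Spec A=\Spec\C[h_0]\times J'$. We obtain an isomorphism of complexes
$$C(A)\cong\Omega^\bullet(J')\otimes C',$$
where $\Omega^\bullet(J')$ is the algebraic de Rham complex, and $C'$ is generated by $h_0$ and the jets of $\tilde\xi$ and the $\tilde\pi_i$.

Filter $C'$ by powers of the odd element $\delta h_0$. The first page is $\C[h_0,\delta h_0]\otimes H(C(\mathfrak s))$. Here $\mathfrak s$ is the dg Lie algebra
$$\{\eta\in\g^1:\eta(y_1)=0\}\oplus\g^2\oplus\dots\oplus\g^{n-1}$$
with differential $\{y_1,-\}$. In terms of closed forms this differential is $dy_1\wedge$. By the Poincar\'e lemma along the level sets of $y_1$, the cohomology of $\mathfrak s$ consists of the one-forms $\phi(y_1)dy_1$. Filtering by arity, we find that $H(C(\mathfrak s))$ is a subquotient of the free algebra on the duals of the forms $y_1^kdy_1$.

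The whole construction is equivariant for the rescaling of $x_2$, which rescales $y_2$. The duals of $y_1^kdy_1$ have weight $-1$ for this action. The classes in $H(\Omega^\bullet(J'))$ have weight $0$, as do $h_0$ and $\delta h_0$. So all weights on $H(C(A))$ are non-positive. Since $E/n-x_2\theta_2$ is divergence-free, this weight agrees with $w$ on cohomology. Now use \eqref{TC}.
\end{proof}

\begin{lemma}\label{support}
Let $M$ be a localization of $B$, or a quotient of one such module by another. Then $C(M)$ is regular. Consequently $\cL$ is exact on short exact sequences of these modules.
\end{lemma}
\begin{proof}
By Lemma \ref{tensor} it suffices to show that $M$ is regular. Consider the variational bicomplex $\wedge[dx]\otimes\Omega^\bullet(J)\otimes M$. By Cartan's formula, its total cohomology is $\wedge[dx]\otimes H_{\rm dR}(J;M)$.

The module $M$ is supported on $Z$. By Kashiwara's lemma it is free over $\C[\pa/\pa h_1,\dots,\pa/\pa h_n]$, and its de Rham cohomology vanishes in degrees below $n$.

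On the other hand, the forms $dh_\alpha$ span a free $\C[D]$-module. So the rows of positive vertical degree have horizontal cohomology only in total degrees greater than $n$. Hence for $r<n$ the group $H^r_{\rm hor}(M)$ equals the total cohomology, and is zero.
\end{proof}

\begin{proposition}\label{localization}
For $w>0$ and all $\nu$,
$$H^m(T(\g))_{\nu,w}\cong H^{m-2n}(\cL(B))_{\nu,w}.$$
Moreover $H^m(T(\g))$ has no part of positive scaling weight for $m<2n$.
\end{proposition}
\begin{proof}
Apply $T$ to the exact \v Cech complex
$$0\to R\to\bigoplus R[h_i^{-1}]\to\dots\to R[(h_1\cdots h_n)^{-1}]\to B\to0 .$$
In positive scaling weight, Lemma \ref{nocrit} gives $H^m(T(R))=H^{m-n}(T(B))$, compatibly with the action of $\mathfrak{sl}_n$. Now apply Lemma \ref{support} and \eqref{TL}.
\end{proof}

\subsection{Morse points}

In this subsection and the next, $n\ge3$ and $w>0$ is even. Let $\Hess=\det(\pa_i\pa_jh)$, let $B^\circ=B[\Hess^{-1}]$, and let $Z^\circ\subset Z$ be the locus where $\Hess\ne0$.

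We use the following description of residues twice. Suppose that $a_1,\dots,a_n\in R$ and that $\det(D_ia_j)$ has been inverted. Filter local cohomology along $\{a=0\}$ by the order of the pole. On the graded module, the $D_i$ are invertible linear combinations of the operators $\pa/\pa a_j$. So the residue along $a$ identifies the quotient by total derivatives with functions on $\{a=0\}$.

Taking $a_j=h_j$, we get
$$\cL(B)\subset\cL(B^\circ)=\cO(Z^\circ)\otimes G .$$
The inclusion follows from Lemma \ref{support}. Thus a cochain in $\cL(B^\circ)$ is a function of the jets of the fields at a nondegenerate critical point of $h$. The differential is the action of $\g$, with the critical point allowed to move.

Examples of cocycles are the critical value $h_0$, the function $\Hess$, and the coefficients $R_k$ of the formal Gaussian expansion
$$\int e^{h/u}\,\Omega\ \sim\ (-2\pi u)^{n/2}e^{h_0/u}\Hess^{-1/2}\,(1+R_1u+R_2u^2+\cdots).$$

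\begin{lemma}\label{morse}
We have $H^1(\cL(B^\circ))_{\nu,w}=0$. The group $H^0(\cL(B^\circ))_{\nu,w}$ is the part of Hodge weight $\nu$ in $\Hess^{w/2}\,\C[h_0,R_1,R_2,\dots]$.
\end{lemma}
\begin{proof}
The second statement is a form of Vey's volume preserving Morse lemma \cite{Ve}. We prove both together.

An invariant one-cochain assigns to $\xi$ a function $\varphi(\xi)$ of $h$. Write $\xi\cdot$ for differentiation along $\xi(h)$. The cocycle conditions are
\begin{equation}\label{cocycle}
\varphi(\{h,\pi_2\})=0,\qquad\xi_1\cdot\varphi(\xi_2)-\xi_2\cdot\varphi(\xi_1)=\pm\varphi([\xi_1,\xi_2]).
\end{equation}
Let $\eta$ be an affine divergence-free field. Invariance of $\varphi$ and \eqref{cocycle} give $\xi\cdot\varphi(\eta)=0$ for all $\xi$. Hence $\varphi$ vanishes on brackets of such fields. These fields form a perfect Lie algebra, so $\varphi(\eta)=0$. It remains to consider fields $\xi$ vanishing to second order at the critical point, which we put at the origin.

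Invariant cochains of scaling weight $w$ are semi-invariants of $GL_n$, and $GL_n$ is transitive on nondegenerate Hessians. So they correspond to $O_n$-invariant cochains on the slice
$$h=h_0+\sigma+h_{\ge3},\qquad\sigma=\tfrac12\sum x_i^2 .$$
The differential is linear over $\C[h_0]$. For each power of $h_0$, the two weights bound the polynomial degree in $h_{\ge3}$.

We use two standard facts about the relative de Rham complex of $\sigma$ \cite{Br}. First, since $n\ge3$, the kernel of $\xi\mapsto\xi(\sigma)$ on divergence-free fields is $\{\sigma,\g^2\}$. Second, the image $W$ of the fields vanishing to second order has the complement $\langle\sigma^2,\sigma^3,\dots\rangle$ among series of order at least three.

Let $\varphi_k$ be the part of $\varphi$ of lowest polynomial degree $k$ in $h_{\ge3}$. The first equation in \eqref{cocycle} shows that $\varphi_k(\xi)$ depends only on $\xi(\sigma)$. So $\varphi_k$ is a polynomial one-form along the constant distribution $W$. The second equation shows that it is closed along $W$. It therefore has a polynomial primitive $\Phi$ of degree $k+1$, which we average over $O_n$. Subtracting $\pm\delta\Phi$ from $\varphi$ raises $k$. After finitely many steps we reach zero.

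In the same way, the lowest part of a zero-cocycle is constant along $W$. The lowest part of $R_k$ is a linear function on series of degree $2k+2$, which is non-zero on $\sigma^{k+1}$. So these linear functions are coordinates on the quotient by $W$. Subtracting polynomials in $h_0$ and the $R_k$ proves the second statement.
\end{proof}

\subsection{The caustic}

Let $n>3$. Write $x=(x',x'')$ with $x'\in\C^3$, and let $B_3$ denote the module $B$ in dimension three. Substitute $h(x')+\frac12\sum(x''_i)^2$ for $h$, and substitute polyvector fields on $\C^3$ for the other components of $q$. This defines a chain map
$$\Sigma:\cL(B^\circ)\to\cL(B_3^\circ).$$
Taking first the residue in $x''$ shows that $\Sigma$ maps $\cL(B)$ to $\cL(B_3)$.

A rescaling of $h$ can be compensated in the quadratic term by a rescaling of $x''$. Hence $\Sigma$ takes invariant cochains of weights $(\nu,w)$ to invariant cochains of weights $(\nu-(n-3)w/2,\ w)$. It preserves $h_0$, $\Hess$ and the $R_k$. By Lemma \ref{morse}, \emph{$\Sigma$ is bijective on $H^0(\cL(B^\circ))$ in these weights.}

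\begin{lemma}\label{caustic}
Let $\Phi\in\cL^0(B^\circ)$. If $\delta\Phi\in\cL^1(B)$ and $\Sigma\Phi\in\cL^0(B_3)$, then $\Phi\in\cL^0(B)$.
\end{lemma}
\begin{proof}
For a Morse function $h$ close to a germ with an isolated critical point, let $S_\Phi(h)$ be the sum of $\Phi$ over the critical points near the origin. For a cochain in $\cL(B)$, this sum is a Grothendieck residue over a fixed cycle. It then extends holomorphically to all members of any family of functions $h$.

We first express membership in $\cL^0(B)$ by this property. Put
$$B_1=B^\circ/B,\qquad a=(\Hess,h_2,\dots,h_n),\qquad\kappa=\det(D_ia_j).$$
The support $Z_1=Z\cap\{\Hess=0\}$ of $B_1$ is irreducible. The function $\kappa$ is non-zero at its point
$$h_*=x_1^3+\tfrac12\sum_{i\ge2}x_i^2 .$$
So $B_1\to B_1[\kappa^{-1}]$ is injective. By Lemma \ref{support} and the residue along $a$,
$$\cL^0(B^\circ)/\cL^0(B)\ \subset\ \cL^0(B_1[\kappa^{-1}])=\cO(Y)[h_1^{-1}]/\cO(Y),$$
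where $Y=\{a=0,\ \kappa\ne0\}$.

The image of $\Phi$ is, up to sign, the polar part of $S_\Phi$ along $h_1=0$. To see this, represent $\Phi$ by $b\in B^\circ$, and take the residue of $b\,\Omega$ along the smooth curve $h_2=\dots=h_n=0$. This gives a meromorphic one-form on the curve. Near the origin its poles are the two critical points of $h$ and the zero of $\Hess$. The sum of the three residues is a contour integral, so it is holomorphic in $h$.

Suppose that this polar part is not zero. Its leading coefficient $\lambda$ is a non-zero regular function on $Z_1\cap\{\kappa\ne0\}$, depending on finitely many jets. At a germ where $\lambda\ne0$, the function $S_\Phi$ has a pole in every family which unfolds the $A_2$ point transversally. Indeed, such a family can be translated into $Y$, and $h_1$ is then a coordinate on its base.

Consider the families
$$h^{(t)}=\Big(k(x_1)+tx_1+\tfrac12\sum_{i\ge2}x_i^2\Big)\circ\phi .$$
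Here $k$ is close to $x_1^3$, with $k'(0)=k''(0)=0$. The map $\phi$ is a composition of flows of polynomial divergence-free fields vanishing at $0$. For $\phi=\mathrm{id}$ we have $S_\Phi=S_{\Sigma\Phi}$, which is holomorphic at $t=0$. The derivative of $S_\Phi$ along each flow is $\pm S_{\delta\Phi}$, which is also holomorphic. So $S_\Phi(h^{(t)})$ has no pole, and $\lambda(h^{(0)})=0$.

Finally, the germs $h^{(0)}$ are Zariski dense in $Z_1$ at every finite jet order. It suffices to check this on the tangent space at $h_*$. That space is spanned by $1$, the $x_1^j$ with $j\ge3$, and the monomials of degree at least two which are divisible by some $x_i$ with $i\ge2$. The first two kinds are variations of $k$. A monomial of the last kind can be written $x_i\pa_1\psi$, and
$$(\pa_1\psi\,\pa_i-\pa_i\psi\,\pa_1)(h_*)=x_i\pa_1\psi-3x_1^2\pa_i\psi .$$
The second term has higher degree than the first, so the claim follows by descending induction on the degree. Hence $\lambda=0$, which is a contradiction.
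\end{proof}

\subsection{The vanishing theorem}\label{sec-vanishing}

\begin{proof}[Proof of Theorem \ref{key}]
By \eqref{TC}, Lemma \ref{minimal} and Proposition \ref{localization}, it suffices to prove the same statements for $H^m(T(\g))_{\nu,w}$.

If $g=1$ or $n=3$, then $\nu=0$, and Proposition \ref{weightzero} applies. If $n=2$ and $g\ge2$, then $\nu<0$. In this case $\g$ consists of functions and vector fields, so it has no cochains of negative Hodge weight.

Let $n>3$ and $g\ge2$. By Proposition \ref{localization} we must show that $H^0$ and $H^1$ of $\cL(B)_{\nu,w}$ vanish. The map $\Sigma$ takes these weights to $(0,w)$. By Propositions \ref{weightzero} and \ref{localization} in dimension three,
$$H^0(\cL(B_3))_{0,w}=H^1(\cL(B_3))_{0,w}=0 .$$
Since $\Sigma$ is injective on zero-cocycles, $H^0(\cL(B))_{\nu,w}=0$.

Let $\varphi\in\cL^1(B)$ be an invariant cocycle. By Lemma \ref{morse}, $\varphi=\delta\Phi$ for some $\Phi\in\cL^0(B^\circ)$. In dimension three, $\Sigma\varphi=\delta\Psi$ for some $\Psi\in\cL^0(B_3)$. The difference $\Sigma\Phi-\Psi$ is a zero-cocycle of $\cL(B_3^\circ)$. It therefore equals $\Sigma\Phi'$ for a zero-cocycle $\Phi'$ of $\cL(B^\circ)$. Lemma \ref{caustic} applies to $\Phi-\Phi'$, and shows that $\varphi=\delta(\Phi-\Phi')$ is exact in $\cL(B)$.
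\end{proof}

\section{Quantization}

\subsection{The one-loop anomaly}

An element of $\cL(V)$ extends to Dolbeault fields on $\C^n$, and integration against $\Omega$ makes it a local functional. This is an injective chain map, which takes $\cL^{n+1}$ to degree $1$.

\begin{proposition}\label{oneloop}
On flat $\C^n$ the obstruction $O_1$ is exact in $\Loc_1$.
\end{proposition}
\begin{proof}
\emph{Step 1: wheels.} The estimates in this step are those of \cite{Wi}, with the change of variables of \cite{BG}. We give the form that we need.

For an edge with difference of endpoints $z$ and heat time $s$, put $y=\bar z/4s$. Consider
$$e^{-z\cdot y}\,d^ny\ \delta(\theta-\theta').$$
Apply $\pa=\sum\pa_{z_i}\pa_{\theta_i}$ to it. Up to constants, the component without $ds$ is the regularized kernel $K_s$, and the component with $ds$ is the integrand of the propagator. The derivative $\pa_{z_i}$ only multiplies by $-y_i$.

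In a wheel with $N$ edges we have $\sum_es_ey_e=0$. If $N\le n$, then $(y_e)$ lies in a proper complex subvariety of $(\C^n)^N$. Hence $\prod_ed^ny_e=0$, and the wheel vanishes.

For general $N$, put $\tau=\sum s_e$ and $\lambda_e=s_e/\tau$. The vector fields
$$\pa_{z_e}-\sum_{e'}\lambda_{e'}\pa_{z_{e'}}$$
are tangent to $\sum z_e=0$, and they multiply the Gaussian by $-y_e$. So integration by parts turns each factor $y_e$ into holomorphic derivatives of the external fields, with bounded coefficients. The product of the scalar heat kernels has total mass $(4\pi\tau)^{-n}$. The integrand in the heat times is therefore $O(\tau^{-n})$.

It follows that a wheel of $N\ge n+1$ propagators converges and is $O(L^{N-n})$. No counterterms are needed at one loop.

Let $\epsilon$ be a lower cut-off on the heat times. The classical master equation expresses the one-loop failure of the quantum master equation as the limit, for $\epsilon\to0$, of a sum over one-loop graphs with one marked edge. The marked edge carries $K_\epsilon-K_0$, or $K_\epsilon$ if it is a self-loop. If this edge is off the loop, the limit is zero.

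We obtain $O_1$ by then letting $L\to0$. This removes the graphs with trees attached to the loop. It removes the $K_0$ terms, which are wheels of propagators. It also removes the wheels with $N\ge n+2$ edges, which are $O(L^{N-1-n})$.

There remain the wheels with one edge $e=0$ carrying $K_\epsilon$, and with $n$ propagators. Their antiholomorphic forms contribute the factor
$$\det(y_1,\dots,y_n)=\lambda_0\det(y_1-y_0,\dots,y_n-y_0),\qquad\lambda_0=\epsilon/\tau .$$
Rescale the heat times by $\epsilon$. The integrand is then $O(\tau^{-n-1})$ on $[1,\infty)^n$, so dominated convergence applies, and the Gaussian concentrates on the diagonal. Hence $O_1$ is the image of an element $o\in\cL^{n+1}(V)$. It has $2n+1$ derivatives: $n$ from the determinant, and one from $\pa$ on each edge. So $o$ is a cocycle of weights $(0,0)$. It is invariant under $SU(n)$, hence under $SL_n$.

\emph{Step 2: the supertrace.} We show that $o$ restricts to zero on $\g$. On fields with only a $u^0$ component, only the cubic vertex of $I$ occurs. Take arguments $U_a(\theta)e^{p_a\cdot x}$ for $0\le a\le n$, made even by auxiliary parameters. The dependence of a wheel on $\theta$ is a supertrace
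$$\operatorname{Str}_{\C[\theta]}\big(\pa_{\theta_{i_0}}U_0\,\pa_{\theta_{i_1}}U_1\cdots\pa_{\theta_{i_n}}U_n\big).$$
An operator $v(\theta)\pa_\theta^{\,I}$ has supertrace zero unless $|I|=n$, and then its supertrace is $\pm\int v\,d^n\theta$. So exactly one of the $n+1$ derivatives acts on some $U_a$. The symbol of $o$ on these arguments has the form
$$\sum_a\int d^n\theta\ \big(v_a(p)\cdot\pa_\theta U_a\big)\prod_{b\ne a}U_b ,$$
where $v_a$ is a covector-valued polynomial of degree $2n+1$.

By averaging, we may assume that the $v_a$ are equivariant under $SU(n)$ and under permutations of the arguments. Invariant theory gives
$$v_a=\det(p_1,\dots,p_n)^2\sum_bc_{ab}\,p_b .$$
The square of the determinant is symmetric, and $\sum p_b=0$. So $v_a$ is a constant multiple of $\det(p_1,\dots,p_n)^2\,p_a$. Now $p_a\cdot\pa_\theta U_a$ is the divergence of the $a$-th argument, which vanishes on $\g$.

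By Proposition \ref{weightzero} and Lemma \ref{minimal}, the class of $o$ in $H^{2n+1}(T(V))$ is zero. The complex $C(V)$ is regular, so $o$ is exact in $\cL(V)$ by \eqref{TL}.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem \ref{main} (1) and (2)]
The tree level flow of $I$ is a quantization modulo $\hbar$ which satisfies the dilaton equation. By Lemma \ref{dilaton}, the first obstruction is a class $[O_1]\in H^1(\Def_1)$.

Near any point, choose coordinates in which $\Omega=dx_1\cdots dx_n$ and the K\"ahler potential is $c|x|^2+O(|x|^3)$. Cut off the error term in a small ball. This gives a second complete K\"ahler metric, which is flat on a smaller ball and unchanged outside the first one.

By Theorem \ref{costello} 3) and Proposition \ref{oneloop}, the obstruction of the second metric is exact on the flat ball. By Proposition \ref{global} it is zero. Outside the first ball, the obstruction of the original metric is therefore exact. Applying Proposition \ref{global} again gives $[O_1]=0$.

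For $g\ge2$ we have $H^1(\Def_g)=0$. So the quantization extends to all genera by induction.

Given two quantizations, we construct a homotopy by induction on $g$, starting from the constant homotopy in genus zero. Let $\mathcal A_0$ be the complex of polynomial forms on the interval which vanish at its endpoints. The obstruction to extending a homotopy to genus $g$, with the prescribed endpoints, lies in
$$H^1(\Def_g\otimes\mathcal A_0)=H^0(\Def_g)=0 .$$
This proves (1).

For compact $X$, take $\rho=1$ and $L=\infty$. Harmonic fields are killed by $\pa$, so $K_\infty=0$. The master equation becomes $QF[\infty]=0$. Hence the Taylor coefficients of $F_g[\infty]$ descend to the $Q$-cohomology of the fields. Harmonic representatives identify this cohomology with $H^\bullet(X,\wedge^\bullet T_X)[[u]]$. A homotopy changes $F[\infty]$ by a $Q$-exact term. This proves (2).
\end{proof}

\subsection{Landau-Ginzburg models}

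Let $f$ be holomorphic on $X$. The twisted operator of \cite{LW} is $\dbar_f=\dbar+\{f,-\}$. We write $\PV_c(X)[u]$ for the compactly supported fields which are polynomial in $u$.

\begin{proof}[Proof of Theorem \ref{main} (3)]
Let $F$ be a quantization given by (1). For $q\in\PV_c(X)[u]$ put
$$F^f[r](q)=F[r](q-f).$$
In terms of Taylor coefficients, for $N\ge1$,
$$F^f_{g,N}[r](q_1,\dots,q_N)=\sum_{\ell\ge0}\frac{(-1)^\ell}{\ell!}\,F_{g,N+\ell}[r](q_1,\dots,q_N,\underbrace{f,\dots,f}_{\ell}).$$
Each term is defined, because the coefficients of $F$ have proper support. Each argument $f$ contributes $1$ to the Hodge weight. So for homogeneous $q_a$, at most one value of $\ell$ occurs, and the sum is finite.

The same count shows that, on given arguments, the equations for $F^f$ involve only finitely many terms. The contractions $\pa_P$ and $\Delta_r$ commute with translation by $f$. So does $Q$, because $Qf=0$. Hence $F^f$ solves the renormalization group equation and the quantum master equation.

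Its classical limit is $I(q-f)$. Under \eqref{cone}, the point $q=-f$ corresponds to $\mu=-f$. Write $\mu=-f-\Gamma$. The linear part of the resulting change of coordinates is $\Gamma\mapsto-[e^{f/u}\Gamma]_+$, which is invertible on $\PV_c(X)[u]$. Equation \eqref{dmu} becomes
$$\delta\Gamma=(\dbar_f+u\pa)\Gamma+\tfrac12\{\Gamma,\Gamma\}.$$
This is the Maurer-Cartan vector field of the Landau-Ginzburg dg Lie algebra.
\end{proof}

\begin{thebibliography}{BCOV}
\bibitem[AT]{AT} L. Amorim, J. Tu, \emph{On the Morita invariance of categorical enumerative invariants}, arXiv:2209.02744.
\bibitem[BK]{BK} S. Barannikov, M. Kontsevich, \emph{Frobenius manifolds and formality of Lie algebras of polyvector fields}, Internat. Math. Res. Notices (1998), 201--215.
\bibitem[BBH]{BBH} G. Barnich, F. Brandt, M. Henneaux, \emph{Local BRST cohomology in gauge theories}, Phys. Rep. 338 (2000).
\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, \emph{Kodaira-Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994), 311--427.
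\bibitem[Br]{Br} E. Brieskorn, \emph{Die Monodromie der isolierten Singularit\"aten von Hyperfl\"achen}, Manuscripta Math. 2 (1970).
\bibitem[BG+]{BG} K. Budzik, D. Gaiotto, J. Kulp, J. Wu, M. Yu, \emph{Feynman diagrams in four-dimensional holomorphic theories and the Operatope}, J. High Energy Phys. (2023).
\bibitem[Co]{Co} K. Costello, \emph{Renormalization and effective field theory}, Math. Surveys Monogr. 170, Amer. Math. Soc., 2011.
\bibitem[CL1]{CL1} K. Costello, S. Li, \emph{Quantum BCOV theory on Calabi-Yau manifolds and the higher genus B-model}, arXiv:1201.4501.
\bibitem[CL2]{CL2} K. Costello, S. Li, \emph{Quantization of open-closed BCOV theory, I}, arXiv:1505.06703.
\bibitem[Li]{Li} S. Li, \emph{Vertex algebras and quantum master equation}, J. Differential Geom. 123 (2023).
\bibitem[LW]{LW} S. Li, H. Wen, \emph{On the $L^2$-Hodge theory of Landau-Ginzburg models}, arXiv preprint, 2019.
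\bibitem[LZ]{LZ} S.-Q. Liu, Y. Zhang, \emph{On quasi-triviality and integrability of a class of scalar evolutionary PDEs}, J. Geom. Phys. 57 (2006).
\bibitem[Mi]{Mi} T. Milanov, \emph{Analyticity of the total ancestor potential in singularity theory}, Adv. Math. 255 (2014).
\bibitem[Sa]{Sa} K. Saito, \emph{Period mapping associated to a primitive form}, Publ. Res. Inst. Math. Sci. 19 (1983).
\bibitem[Ve]{Ve} J. Vey, \emph{Sur le lemme de Morse}, Invent. Math. 40 (1977).
\bibitem[WY]{WY} M. Wang, J. Yan, \emph{Feynman graph integrals on K\"ahler manifolds}, arXiv preprint, 2025.
\bibitem[Wi]{Wi} B. Williams, \emph{Renormalization for holomorphic field theories}, Comm. Math. Phys. 374 (2020).
\end{thebibliography}

\end{document}
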